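\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Group equivariance, hidden monopoles, and confinement\\ in three-dimensional lattice gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a lower bound for the Bayes risk in equivariant statistical models on the square lattice. It yields Wilson's area law at every coupling for three-dimensional lattice gauge theories whose gauge group has a central circle, including $U(N)$ with the Wilson action.
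\end{abstract}

\section{Introduction}

Lattice gauge theories were introduced by Wilson \cite{Wi74} to explain why quarks are not observed in isolation. His criterion for confinement is the area law: the expected holonomy around a large loop should decay exponentially in the enclosed area. This is known for small inverse coupling $\beta$ (see \cite{OS78}, and \cite{CNS25} for a recent development). The continuum limit, however, concerns large $\beta$. There the area law can fail, as it does for $U(1)$ in four dimensions \cite{Gu80,FS82}.

Our subject is dimension three, where Polyakov \cite{Po77} predicted that magnetic monopoles enforce the area law at every coupling. To describe what is known, let $G$ be a compact group and attach an element $U_e\in G$ to each oriented edge $e$ of $\Z^3$, with reversed edges carrying inverses. For a closed path $\gamma$, let $U_\gamma$ be the ordered product along $\gamma$. Each plaquette $p$ is viewed as a closed path with a fixed starting point. Given continuous functions $S_p:G\to\mathbb{R}$, a Gibbs measure is a law whose conditional distributions on finite sets of edges have Haar densities proportional to
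\begin{equation}\label{eq:gibbs}
\exp\Big(-\sum_p S_p(U_p)\Big),
\end{equation}
the sum being over the plaquettes that meet the set. The standard choice is the Wilson action $S_p(g)=-\beta\operatorname{Re}\tr g$ for $G\subseteq U(N)$. For a unitary representation $\varrho$, the Wilson loop is $W_\gamma=\tr\varrho(U_\gamma)/\dim\varrho$. We write $W_{R,T}$ if $\gamma$ bounds an $R\times T$ rectangle in a coordinate plane. G\"opfert and Mack confirmed the prediction for one particular action.

\begin{theorem}[\cite{GM82}]\label{thm:GM}
Let $G=U(1)$, let $\varrho$ be the defining representation, and consider the Villain action $\exp(-S_p(\ee^{\ii t}))=\sum_{k\in\Z}\exp(-\beta(t+2\pi k)^2/2)$. Then, for every $\beta>0$, the string tension $\lim_{R,T\to\infty}-(RT)^{-1}\log \E W_{R,T}$ is strictly positive.
\end{theorem}

The proof factorizes the model exactly into a Gaussian field and a Coulomb gas of monopoles, and then uses a cluster expansion. The factorization is special to the Villain action. For the Wilson action, and for non-abelian groups, one has a weaker bound due to Glimm and Jaffe \cite{GJ77} and Fr\"ohlich \cite{Fr79}. A short proof was recently given by Chatterjee \cite{Ch26}.

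\begin{theorem}[\cite{GJ77,Fr79,Ch26}]\label{thm:log}
Let $G\subseteq U(N)$ contain all scalar unitary matrices, let $\varrho$ be the defining representation, and consider the Wilson action. Then, for every $\beta>0$, there is a constant $c>0$ such that
\[
|\E W_{R,T}|\leq \exp\big(-cT\log (R+1)\big),\qquad R\leq T.
\]
\end{theorem}

Thus the potential between two static charges grows at least logarithmically, whereas the area law requires linear growth. To our knowledge, Theorem \ref{thm:log} is the best available bound for the Wilson action at large $\beta$, even for $G=U(1)$.

We close this gap by replacing $\log(R+1)$ with $R$. Our main result, Theorem \ref{thm:area}, gives the area law for every smooth plaquette action, every Gibbs measure and every representation that is charged under a central circle. In addition, Theorem \ref{thm:temp} shows that linear confinement persists up to temperatures of order $1/\beta$.

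The proof is statistical, and we phrase it in the equivariant language of Wahl \cite{Wa21}. There, if a model and a derived parameter are both equivariant under a compact group, then the Bayes risk for the uniform prior can be bounded by comparing the model with its own translates in $\chi^2$-divergence. We use the invariance of the Haar measure to plant such an estimation problem inside the gauge theory. We translate the field by a random twist, which depends on an unknown parameter and contains monopoles at random positions. The Wilson line then becomes an equivariant derived parameter. A $\chi^2$-bound shows that the twist cannot be detected locally, and this forces the expectation of the Wilson line to be exponentially small.

Several other ingredients are classical. The reduction of the area law to a problem in a slab goes back to \cite{DF80,MP80} (see also \cite{Ch21}). We also use disagreement percolation \cite{BM94}, the second moment method for mixtures \cite{IS03}, and a cancellation of first order terms familiar from proofs of the Mermin--Wagner theorem \cite{Pf81}. The slab problem is two-dimensional, but its symmetry is abelian, so the recent theorems on exponential decay in $O(N)$ models with $N\geq3$ \cite{OA26,DHY26} do not apply to it.

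\section{A Bayes risk bound for equivariant models on the square lattice}\label{sec:abstract}

This section contains the abstract inequality. Gauge theories return in Section \ref{sec:appl}.

Fix integers $m,n\geq2$, write $|u|$ for the maximum norm on $\Z^2$, and let $\Lambda=\{u\in\Z^2:|u|\leq n\}$. Let $\cQ$ be the set of unit squares with corners in $\Lambda$. The parameter space is
\[
\Theta=\{s\in\Z_m^\Lambda: s_u=0\text{ whenever }|u|=n\}.
\]
The observation $\phi$ takes values in $\T^E$, where $E$ is a finite set and $\T=\mathbb{R}/2\pi\Z$. We consider a model $(\mathbb{P}_s)_{s\in\Theta}$ with Haar densities
\begin{equation}\label{eq:model}
\frac1Z\prod_{Q\in\cQ}w_Q(s,\phi),
\end{equation}
where the $w_Q:\Z_m^\Lambda\times\T^E\to(0,\infty)$ are continuous and $Z$ does not depend on $s$. We require locality and invariance.

\begin{description}
\item[(A1)] $w_Q(s,\phi)$ depends on $s$ only through the four corners of $Q$, and on $\phi$ only through the coordinates in a set $E_Q\subseteq E$.
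\item[(A2)] $w_Q(s+1,\phi)=w_Q(s,\phi)$, where $1\in\Z_m$ is added at every site of $\Lambda$.
\end{description}

For $|u|\leq n-2$, let $\cQ_u$ consist of the $16$ squares in $u+[-2,2]^2$, and let $E_u=E\setminus\bigcup_{Q\notin\cQ_u}E_Q$. The last condition says that local changes of $s$ are hard to detect. It involves a number $\varepsilon>0$.

\begin{description}
\item[(A3)] Let $|u|\leq n-2$, let $s,s'\in\Theta$ agree outside $u+\{-1,0,1\}^2$, and fix any values of $(\phi_e)_{e\notin E_u}$. Then $\prod_{Q\in\cQ_u}w_Q(s,\cdot)$ and $\prod_{Q\in\cQ_u}w_Q(s',\cdot)$ have the same integral over $\T^{E_u}$. The two probability measures obtained by normalizing them have total variation distance at most $\varepsilon$.
\end{description}

For an integer $q\notin m\Z$, let $\omega=\ee^{2\pi\ii q/m}$ and consider the derived parameter $\psi(s)=\omega^{s_0}$. It is equivariant, since $\psi(s+1)=\omega\psi(s)$. We draw $s$ uniformly from $\Theta$, draw $\phi$ from $\mathbb{P}_s$, and write $\bar\psi(\phi)=\E(\psi(s)\mid\phi)$.

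\begin{proposition}\label{prop:main}
Suppose that (A1)--(A3) hold with
\[
\varepsilon\leq\varepsilon_m:=(4m^9)^{-1}(8\ee^2m)^{-16}.
\]
Then $\E|\bar\psi(\phi)|\leq \ee^{-n}$. In particular, every estimator $\hat\psi$ satisfies
\[
\E|\hat\psi(\phi)-\psi(s)|^2\geq1-\ee^{-n}.
\]
\end{proposition}

\begin{remark}
As in \cite[Proposition 1]{Wa21}, the prior is uniform and no unbiasedness is assumed, because equivariance takes its place. The translations in \cite{Wa21} are infinitesimal. Here we translate by a fixed amount and multiply local bounds along paths, which produces the exponential rate. Percolation bounds for estimation on graphs also appear in \cite{AMMSS18,PW20}. Condition (A3) differs from the assumptions there in that it places no restriction on the strength of a single factor $w_Q$.
\end{remark}

\section{Proof of Proposition \ref{prop:main}}

We first compare the posterior with its translate for fixed data, and then average over the data.

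\subsection{Reduction to a sum over paths}

Fix $\phi$. Call two sites neighbours if their distance in the maximum norm is $1$. The posterior $\nu$ is proportional to $\prod_Qw_Q(\cdot,\phi)$ on $\Theta$. By (A1), it is a Markov field for this neighbour relation. For $|u|<n$, each assignment of values to the eight neighbours of $u$ determines a conditional law of $s_u$. Let $\tau_u=\tau_u(\phi)$ be the largest total variation distance between two such laws.

\begin{lemma}\label{lem:paths}
We have
\[
|\bar\psi(\phi)|\leq\frac m2\sum_\gamma\prod_{u\in\gamma}\tau_u,
\]
where $\gamma$ runs through all sequences of $n-1$ distinct sites that start at $0$ and in which consecutive sites are neighbours.
\end{lemma}

\begin{proof}
Let $\nu'$ be the image of $\nu$ under $s\mapsto s+1$. By (A2), it is the Markov field with the same weights and with boundary value $1$ instead of $0$. The mean of $\psi$ under $\nu'$ is $\omega\bar\psi$, and $|1-\omega|\geq4/m$. Hence every coupling $(s,s')$ of $\nu$ and $\nu'$ satisfies
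\[
|\bar\psi|\leq \frac m2\Pr(s_0\neq s_0').
\]

We use the coupling of \cite{BM94}. At the start only the boundary sites are revealed, and they all disagree. As long as some unrevealed site has a disagreeing revealed neighbour, take the first such site $u$ in a fixed order. Sample $(s_u,s_u')$ from an optimal coupling of the two conditional laws given the revealed values. When no such site is left, the two conditional laws of the remaining sites coincide by the Markov property, and we sample these sites identically.

The two laws used at $u$ are mixtures of the single-site laws above. So $u$ disagrees with conditional probability at most $\tau_u$. No site is sampled twice, and therefore all sites of a given sequence $\gamma$ disagree with probability at most $\prod_{u\in\gamma}\tau_u$. Finally, if $0$ disagrees, then a self-avoiding path of disagreeing sites joins it to the boundary. The first $n-1$ sites of this path form a sequence $\gamma$ as in the statement.
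\end{proof}

\subsection{Averaging over the observation}

The coefficients $\tau_u$ are random and dependent. Condition (A3) controls their joint moments.

\begin{lemma}\label{lem:product}
Let $A\subseteq\{u:|u|\leq n-2\}$ be such that $|u-v|\geq4$ for distinct $u,v\in A$. Then $\E\prod_{u\in A}\tau_u\leq(4m^9\varepsilon)^{|A|}$.
\end{lemma}

\begin{proof}
For the $m^9$ parameters $s'$ that agree with $s$ outside $u+\{-1,0,1\}^2$, put
\[
r_{s'}=\prod_{Q\in\cQ_u}\frac{w_Q(s',\phi)}{w_Q(s,\phi)},\qquad \Delta_u=\sum_{s'}|r_{s'}-1|.
\]
Every single-site law at $u$ is proportional to $m$ of the numbers $r_{s'}$. If $\Delta_u\leq1/2$, such a law gives each value a mass of at least $(1-\Delta_u)/(m(1+\Delta_u))\geq(1-2\Delta_u)/m$. Thus $\tau_u\leq2\Delta_u$, and this bound is trivial if $\Delta_u>1/2$.

Given $s$ and $(\phi_e)_{e\notin E_u}$, the remaining coordinates have a density proportional to $\prod_{Q\in\cQ_u}w_Q(s,\cdot)$. By (A3), the conditional mean of $|r_{s'}-1|$ is at most $2\varepsilon$. Hence that of $\Delta_u$ is at most $2m^9\varepsilon$. For $v\in A\setminus\{u\}$, the sets $\cQ_u$ and $\cQ_v$ are disjoint, so $\Delta_v$ does not depend on the coordinates in $E_u$. We may therefore remove the factors of $\E\prod_{u\in A}2\Delta_u$ one at a time.
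\end{proof}

There are at most $8^{n-2}$ sequences $\gamma$ in Lemma \ref{lem:paths}, and all their sites satisfy $|u|\leq n-2$. Each sequence has at least $(n-1)/16$ sites in one residue class modulo $4\Z^2$. Using Lemma \ref{lem:product} for these sites and $\tau_u\leq 1$ for the others, we get
\[
\E|\bar\psi|\leq\frac m2\,8^{n-2}(8\ee^2m)^{-(n-1)}\leq\ee^{-2(n-1)}\leq \ee^{-n}.
\]
The Bayes risk equals $1-\E|\bar\psi|^2\geq1-\E|\bar\psi|$. This proves Proposition \ref{prop:main}. \qed

\section{Applications}\label{sec:appl}

We now return to the gauge theory \eqref{eq:gibbs} and make the following assumptions.

\begin{description}
\item[(B1)] There is a continuous homomorphism $z$ from $\T$ into the centre of $G$.
\item[(B2)] For some $K\geq1$, all plaquettes $p$ and all $g\in G$, the function $t\mapsto S_p(z(t)g)$ is twice continuously differentiable, and its second derivative is at most $K$ in absolute value.
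\item[(B3)] $\varrho(z(t))=\ee^{\ii qt}\operatorname{Id}$ for some integer $q\neq0$.
\end{description}

From now on, $C$ denotes absolute positive constants, and $c_q,C_q$ denote positive constants depending only on $q$. The proofs are given in Section \ref{sec:proofs}.

\subsection{Wilson loops and the area law}

\begin{theorem}\label{thm:area}
Assume (B1)--(B3). Then every Gibbs measure on $\Z^3$ satisfies
\[
|\E W_{R,T}|\leq\exp(-\sigma RT)\qquad\text{for all }R,T\geq1,
\]
with $\sigma=c_q\ee^{-CK}$.
\end{theorem}

For the Wilson action and $z(t)=\ee^{\ii t}\operatorname{Id}$, we may take $K=1+N\beta$. This gives the announced improvement of Theorem \ref{thm:log}.

\begin{corollary}
Let $G\subseteq U(N)$ be a closed subgroup containing all scalar unitary matrices, for instance $U(1)$ or $U(N)$. Consider the Wilson action and the defining representation. There are absolute constants $c,C>0$ such that, for all $\beta>0$, all Gibbs measures and all $R,T\geq 1$,
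\[
|\E W_{R,T}|\leq\exp\big(-c\,\ee^{-CN\beta}RT\big).
\]
\end{corollary}

\begin{example}
Let $G$ be a compact connected Lie group, and let $\varrho$ be irreducible and non-trivial on the identity component of the centre. By Schur's lemma, (B1) and (B3) hold for a suitable $z$. If $S_p=S$ for a smooth function $S$, then (B2) holds by compactness. This covers heat kernel actions and mixed actions, and it includes the positivity of the string tension in Theorem \ref{thm:GM}.
\end{example}

\begin{remark}
The functions $S_p$ may vary with $p$ and need not be ferromagnetic. Frustrated and disordered actions are therefore allowed. Taking $S_p=0$ outside a finite region gives the finite-volume theory with free boundary conditions.
\end{remark}

\begin{remark}
The theorem says nothing about groups with finite centre, such as $SU(N)$, and it does not assert a mass gap. An exponentially small string tension is in line with \cite{Po77,GM82}. Our constant in the exponent is far from the one obtained in \cite{GM82} for the Villain action.
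\end{remark}

\subsection{Polyakov loops and positive temperature}

At temperature $1/T$, the lattice $\Z^3$ is replaced by $\Z^2\times(\Z/T\Z)$. For $x\in\Z^2$, the Polyakov loop $W_x$ is the Wilson loop along the vertical circle above $x$. The quantity $-T^{-1}\log|\E W_x\overline{W_y}|$ is the free energy of two opposite static charges.

\begin{theorem}\label{thm:temp}
Assume (B1)--(B3) and $T\geq C_qK$. Then every Gibbs measure on $\Z^2\times(\Z/T\Z)$ satisfies
\[
|\E W_x\overline{W_y}|\leq\exp(-\sigma T|x-y|)\qquad\text{for all }x,y\in\Z^2,
\]
with $\sigma=c_q\ee^{-CK}$.
\end{theorem}

\begin{remark}
For $U(1)$ with the Wilson action, the condition reads $T\geq C(1+\beta)$. A Kosterlitz--Thouless transition to a phase with a logarithmic potential is expected when $T$ is of order $\beta$ (cf.~\cite{SY82}). Thus the condition has the predicted order, although we do not prove a converse here.
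\end{remark}

\section{Proofs for Section \ref{sec:appl}}\label{sec:proofs}

Both theorems will follow from one estimate for an abelian gauge field in a slab. We derive it from Proposition \ref{prop:main}.

\subsection{Specialization to gauge fields in a slab}\label{sec:slab}

A box is a product of three intervals with integer endpoints. An edge or a plaquette of a box is \emph{inner} if it is not contained in the boundary. Plaquettes are oriented by the right-hand rule, with normal $\be_1$, $\be_2$ or $\be_3$. For a $\T$-valued function $\phi$ on edges, $\phi(\gamma)$ is the oriented sum along a path $\gamma$, and $d\phi(p)$ is the sum around $p$.

A \emph{flow} is a real function $b$ on the plaquettes of a box. We write $\dv b(c)$ for the total flow out of a unit cube $c$. We call $b$ \emph{admissible} if it vanishes on the boundary and $\dv b(c)\in2\pi\Z$ for all $c$. The cubes with non-zero divergence are the monopoles of $b$.

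\begin{lemma}\label{lem:flows}
\begin{itemize}
\item[(i)] For every admissible flow $b$, there is a $\T$-valued function $\alpha$ on the edges of the box that vanishes on the boundary and satisfies $d\alpha\equiv b\pmod{2\pi}$.
\item[(ii)] Let $f$ be a real function with sum zero on the unit cubes of a box with side lengths at most $r$. Then $f=\dv b$ for a flow $b$ that vanishes on the boundary and satisfies $|b|\leq2r\max|f|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Set $\alpha'=0$ on the vertical edges and on the bottom face. Define $\alpha'$ on the other horizontal edges, layer by layer, by requiring $d\alpha'\equiv b$ on vertical plaquettes. Both $d\alpha'$ and $b$ have divergence zero modulo $2\pi$ and vanish on the bottom face. By induction on the height, they also agree on horizontal plaquettes. Moreover, $\alpha'$ vanishes on the lateral faces because $b$ does. On the top face we have $d\alpha'\equiv0$. So $\alpha'$ is there the gradient of a function $\chi$ on the vertices, which can be taken to vanish on the rim. Extend $\chi$ by zero and subtract its gradient from $\alpha'$.

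(ii) Let $M_k$ denote averaging in direction $k$, and write
\[
f=(f-M_1f)+(M_1f-M_2M_1f)+M_2M_1f.
\]
The $k$-th term is bounded by $2\max|f|$ and sums to zero along every line in direction $k$. Its partial sums along these lines define the $k$-th component of $b$.
\end{proof}

Now fix a box, fix the values of $\phi$ on its boundary edges, and let $V_p:\T\to\mathbb{R}$ be $C^2$ functions with $|V_p''|\leq K$. For a flow $b$, put
\[
f_b(\phi)=\exp\Big(-\sum_{p\text{ inner}}V_p\big(d\phi(p)+b(p)\big)\Big).
\]
Let $Z_b$ be the Haar integral of $f_b$ over the inner edges, and let $\mu_b$ be the law with density $f_b/Z_b$. If $a$ is any flow and $b$ is admissible, then $f_{a+b}(\phi)=f_a(\phi+\alpha)$ with $\alpha$ from Lemma \ref{lem:flows}(i). The invariance of the Haar measure gives the equivariance property
\begin{equation}\label{eq:equiv}
Z_{a+b}=Z_a,\qquad\text{and}\qquad \phi+\alpha\sim\mu_a\ \text{ if }\ \phi\sim\mu_{a+b}.
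\end{equation}

\begin{proposition}\label{prop:slab}
Let $q\neq0$ and $K\geq1$. There are integers $2\leq h\leq L$, depending only on $q$ and $K$, with $h\leq C_qK$ and $L\leq C_q\ee^{CK}$, such that the following holds. Let $n\geq2$, let $B=[-nL,nL]^2\times[0,h]$, and let $\ell$ be the vertical line of $B$ above the origin. Then, for all $V_p$ as above and all boundary values,
\[
\Big|\int\ee^{\ii q\theta(\ell)}\,\mu_0(d\theta)\Big|\leq\ee^{-n}.
\]
\end{proposition}

In the rest of this subsection we construct the statistical model. Put $m=|q|+1$, and let $L=2^J\geq h$. The values of $h$ and $L$ are chosen in Section \ref{sec:end}. The box $B$ is the union of the blocks $B_Q=LQ\times[0,h]$, $Q\in\cQ$.

\paragraph{The field of one monopole.} Let $y$ be one of the $L^2$ unit squares in $LQ$. For $0\leq j\leq J$, put $h_j=\min(2^j,h)$. Let $D_j(y)$ be the product of $[0,h_j]$ with the dyadic subsquare of $LQ$ that has side $2^j$ and contains $y$. Then $D_0(y)$ is a unit cube, $D_J(y)=B_Q$, and $D_j(y)$ has volume $|D_j|=4^jh_j\leq8|D_{j-1}|$.

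For $j\geq1$, Lemma \ref{lem:flows}(ii) gives a flow on the inner plaquettes of $D_j(y)$ with divergence $1_{D_{j-1}(y)}/|D_{j-1}|-1_{D_j(y)}/|D_j|$. It is bounded by $16/(2^jh_j)$. The sum $g_y$ of these flows vanishes on the boundary of $B_Q$ and satisfies
\begin{equation}\label{eq:divg}
\dv g_y=1_{D_0(y)}-\frac1{L^2h}\qquad\text{on }B_Q.
\end{equation}
If $p$ is a face of a unit cube $c\subseteq B_Q$, then $|g_y(p)|\leq16\eta_y(c)$, where
\[
\eta_y(c)=\sum_{j=0}^J\frac{1(c\subseteq D_j(y))}{2^jh_j}.
\]

\paragraph{The twist.} For $s\in\Z_m^\Lambda$ and $k=1,2$, let $\delta_k(u)\in[0,2\pi)$ be the representative of $2\pi(s_{u+\be_k}-s_u)/m$. If $Q$ has lower left corner $u$, then
\[
\delta_2(u+\be_1)-\delta_2(u)-\delta_1(u+\be_2)+\delta_1(u)=2\pi k_Q\qquad\text{with } k_Q\in\{-1,0,1\},
\]
since the left-hand side is a multiple of $2\pi$ in $(-4\pi,4\pi)$. Define a flow $a_s$ on $B_Q$ by
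\[
a_s(p)=\frac1{Lh}\cdot\begin{cases}
(1-t)\delta_2(u)+t\delta_2(u+\be_1),&p\subseteq\{x_1=L(u_1+t)\},\\
-(1-t)\delta_1(u)-t\delta_1(u+\be_2),&p\subseteq\{x_2=L(u_2+t)\},\\
0,&p\text{ horizontal},
\end{cases}
\]
where $0\leq t\leq1$. The definitions agree on common faces of blocks, and $\dv a_s=2\pi k_Q/(L^2h)$ on $B_Q$. Given positions $y=(y_Q)_{Q\in\cQ}$, set
\[
b_{s,y}=a_s+2\pi k_Q\,g_{y_Q}\qquad\text{on }B_Q.
\]
By \eqref{eq:divg}, this flow has divergence $2\pi k_Q1_{D_0(y_Q)}$ on $B_Q$. Its values on the faces of the blocks do not depend on $y$. Since $|a_s|\leq2\pi/(Lh)$, we have
\begin{equation}\label{eq:envelope}
|b_{s,y}(p)|\leq34\pi\,\eta_{y_Q}(c)\qquad\text{whenever $p$ is a face of a unit cube $c\subseteq B_Q$.}
\end{equation}
For $s\in\Theta$, the flow $b_{s,y}$ vanishes on the boundary of $B$ and is therefore admissible.

\paragraph{The model.} Let $E$ be the set of inner edges of $B$, and let $E_Q$ be the set of those contained in $B_Q$. Let $\mathbb{P}_s$ be the average of $\mu_{b_{s,y}}$ over independent uniform positions $y_Q$. Assign each inner plaquette of $B$ to one block containing it, and put
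\[
w_Q(s,\phi)=\frac1{L^2}\sum_{y_Q}\exp\Big(-\sum_{p\text{ assigned to }B_Q}V_p\big(d\phi(p)+b_{s,y}(p)\big)\Big).
\]
By \eqref{eq:equiv}, the density of $\mathbb{P}_s$ is \eqref{eq:model} with $Z=Z_0$. Condition (A1) holds by construction. Condition (A2) holds because $b_{s,y}$ depends on $s$ only through the $\delta_k$.

It remains to identify the Wilson line. Draw $s$ and $y$ uniformly and independently, and then draw $\phi$ from $\mu_{b_{s,y}}$. Let $\alpha$ be associated with $b_{s,y}$ by Lemma \ref{lem:flows}(i). By \eqref{eq:equiv}, $\theta=\phi+\alpha$ has law $\mu_0$.

Sum the identity $d\alpha\equiv b_{s,y}$ over the wall $\{0\}\times[0,nL]\times[0,h]$. Three sides of this wall lie in the boundary of $B$, where $\alpha=0$. The fourth side is $\ell$, traversed downwards. We obtain
\[
-\alpha(\ell)\equiv\sum_{k=0}^{n-1}\delta_2(k\be_2)\equiv-\frac{2\pi s_0}{m}\pmod{2\pi}.
\]
Hence $\ee^{\ii q\theta(\ell)}=\ee^{\ii q\phi(\ell)}\psi(s)$. Conditioning on $\phi$ gives
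\begin{equation}\label{eq:line}
\Big|\int\ee^{\ii q\theta(\ell)}\,\mu_0(d\theta)\Big|\leq\E|\bar\psi(\phi)|.
\end{equation}

\subsection{A second moment computation}

We now verify (A3). A monopole at a known position is easy to detect when $K$ is large. The next two lemmas show that a monopole at a random position is not.

\begin{lemma}\label{lem:chi}
In any box, let $a$ be a flow and let $b$ be a random admissible flow with finitely many values. If $\tilde b$ is an independent copy of $b$, then
\[
\chi^2(\E\mu_{a+b},\mu_a)\leq\E\exp\Big(K\sum_p|b(p)\tilde b(p)|\Big)-1.
\]
\end{lemma}

\begin{proof}
Since $|V_p''|\leq K$, we have $V_p(t+x+x')+V_p(t)-V_p(t+x)-V_p(t+x')\leq K|xx'|$. Therefore
\[
\frac{f_{a+b}f_{a+\tilde b}}{f_a}\leq\exp\Big(K\sum_p|b(p)\tilde b(p)|\Big)f_{a+b+\tilde b}.
\]
By \eqref{eq:equiv}, all four functions have integral $Z_a$. Integrate, divide by $Z_a$ and take expectations. The left-hand side becomes $1+\chi^2(\E\mu_{a+b},\mu_a)$.
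\end{proof}

\begin{lemma}\label{lem:overlap}
Let $y,\tilde y$ be independent uniform unit squares in $LQ$, and let $O=\sum_c\eta_y(c)\eta_{\tilde y}(c)$. Then, for $0<A\leq h/12$,
\[
\E\,\ee^{AO}\leq1+\frac{\ee^{16A}}L+\frac{24A}h.
\]
\end{lemma}

\begin{proof}
Let $j_0$ be the smallest $j$ with $D_j(y)=D_j(\tilde y)$, and put $r=J-j_0$. Then $\Pr(r\geq t)=4^{-t}$ for $0\leq t\leq J$, so that $\E2^r\leq2$.

For $j\leq k$, the boxes $D_j(y)$ and $D_k(\tilde y)$ share a unit cube only if $k\geq j_0$, and they share at most $4^jh_j$ unit cubes. The same holds with $y$ and $\tilde y$ interchanged. Thus
\[
O\leq2\sum_{k=j_0}^J\sum_{j=0}^k\frac{2^j}{2^kh_k}\leq4\sum_{k=j_0}^J\frac1{h_k}\leq\frac{8\cdot2^r}L+\frac{4(r+1)}h .
\]
By convexity, $\ee^{AO}$ is at most the average of $\exp(16A2^r/L)$ and $\exp(8A(r+1)/h)$. Since $2^r/L\leq1$, the first term is at most $1+\ee^{16A}2^r/L$. The second term equals $(2^{r+1})^\lambda$ with $\lambda=8A/(h\log2)\leq12A/h\leq1$, and so it is at most $1+\lambda2^{r+1}$. Taking expectations gives the claim.
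\end{proof}

\begin{lemma}\label{lem:A3}
Let $A=64\cdot6\cdot(34\pi)^2K$ and suppose that $h\geq12A$. Then the model of Section \ref{sec:slab} satisfies (A3) with
\[
\varepsilon=\Big(\frac{\ee^{16A}}L+\frac{24A}h\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $u,s,s'$ and the coordinates outside $E_u$ as in (A3). Let $B_u$ be the union of the blocks $B_Q$ with $Q\in\cQ_u$. Then $E_u$ is the set of inner edges of $B_u$. In this proof, all flows and all measures $\mu_b$ refer to the box $B_u$.

Let $y,y',y''$ be independent families of uniform positions. On the boundary of $B_u$, the flows $b_{s,y}$ and $b_{s',y'}$ coincide and do not depend on the positions. Hence their difference is admissible in $B_u$, and the boundary plaquettes contribute the same constant to both products in (A3). By \eqref{eq:equiv}, the two integrals in (A3) agree, and the two probability measures are $\E\mu_{b_{s,y}}$ and $\E\mu_{b_{s',y'}}$.

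We compare both with a third measure. The random flows
\[
b=b_{s',y'}-b_{s,y''},\qquad b'=b_{s,y}-b_{s,y''}
\]
are admissible in $B_u$. Moreover, $b$ is independent of $y$, $b'$ is independent of $y'$, and
\[
b_{s,y}+b=b_{s',y'}+b'.
\]
Let $\bar\mu$ be the average of the measures $\mu_{b_{s,y}+b}=\mu_{b_{s',y'}+b'}$ over $y,y',y''$.

Let $\tilde b$ be an independent copy of $b$. A unit cube has six faces, there are $16$ blocks, and each of $b$ and $\tilde b$ involves two positions per block. So \eqref{eq:envelope} gives
\[
K\sum_p|b(p)\tilde b(p)|\leq6(34\pi)^2K\sum_{i=1}^{64}O_i=\frac A{64}\sum_{i=1}^{64}O_i,
\]
where each $O_i$ has the law of $O$ in Lemma \ref{lem:overlap}. By convexity, the expected exponential of the right-hand side is at most $\E\,\ee^{AO}\leq1+\varepsilon^2$.

Now apply Lemma \ref{lem:chi} with $a=b_{s,y}$ for each fixed $y$. Using $\TV\leq\frac12\sqrt{\chi^2}$ and averaging over $y$, we get $\TV(\E\mu_{b_{s,y}},\bar\mu)\leq\varepsilon/2$. The same argument with $b'$ and $a=b_{s',y'}$ gives $\TV(\E\mu_{b_{s',y'}},\bar\mu)\leq\varepsilon/2$. The triangle inequality completes the proof.
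\end{proof}

\subsection{Completion of the proofs}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{prop:slab}]
Let $A$ be as in Lemma \ref{lem:A3}. Take $h=\lceil48A/\varepsilon_m^2\rceil$, and let $L$ be the smallest power of two with $L\geq\max(h,2\ee^{16A}/\varepsilon_m^2)$. Then $h\leq C_qK$ and $L\leq C_q\ee^{CK}$, and (A3) holds with $\varepsilon\leq\varepsilon_m$. The claim follows from \eqref{eq:line} and Proposition \ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
We first pass to an abelian field. Let $F$ be a finite set of edges that contains the loop $\gamma$ and all boxes used below. Let $\theta$ be uniform on $\T^F$, independent of $U$, and zero outside $F$. Put $U'_e=z(-\theta_e)U_e$. The Haar measure is invariant and $z$ is central. Hence, given $U'$, the law of $\theta$ has a density proportional to
\[
\exp\Big(-\sum_pV_p(d\theta(p))\Big),\qquad V_p(t)=S_p(z(t)U'_p),
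\]
and $|V_p''|\leq K$ by (B2). By (B3), we have $W_\gamma(U)=\ee^{\ii q\theta(\gamma)}W_\gamma(U')$, where $|W_\gamma(U')|\leq1$. So it suffices to bound $|\E\,\ee^{\ii q\theta(\gamma)}|$ for this abelian law. After relabelling the axes and translating, we may assume that $\gamma$ bounds $[0,R]\times\{0\}\times[0,T]$. Let $h$ and $L$ be as in Proposition \ref{prop:slab}.

Suppose first that $R\geq2L$ and $T\geq h$, and put $n=\lfloor R/L\rfloor$. Consider the boxes
\[
[-nL,nL]^2\times[jh,(j+1)h],\qquad0\leq j<\lfloor T/h\rfloor,
\]
and condition on all edges that are not inner edges of one of them. No plaquette contains inner edges of two different boxes. Thus the boxes are conditionally independent, and each has a law of the form $\mu_0$. The only edges of $\gamma$ that remain random lie on the central vertical lines of the boxes. Proposition \ref{prop:slab}, together with its complex conjugate, gives
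\begin{equation}\label{eq:large}
|\E\,\ee^{\ii q\theta(\gamma)}|\leq\exp\big(-\lfloor R/L\rfloor\lfloor T/h\rfloor\big)\leq\exp\Big(-\frac{RT}{4Lh}\Big).
\end{equation}

In all other cases we have $\min(R,T)<2L$. Condition on all edges except those on one longest side of the rectangle. Collinear edges share no plaquette, so the remaining edges are conditionally independent. Each has a density proportional to $\ee^{-v}$, where $v$ is periodic and $|v''|\leq4K$. Expanding $v$ around its minimum shows that its oscillation is at most $2\pi^2K$. The density with respect to the Haar probability measure is therefore at least $\kappa=\ee^{-2\pi^2K}$, and its $q$-th Fourier coefficient has modulus at most $1-\kappa$. Hence
\begin{equation}\label{eq:small}
|\E\,\ee^{\ii q\theta(\gamma)}|\leq\exp\big(-\kappa\max(R,T)\big)\leq\exp\Big(-\frac{\kappa RT}{2L}\Big).
\end{equation}
The theorem follows, since $\min(1/(4Lh),\kappa/(2L))\geq c_q\ee^{-CK}$.
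\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:temp}]
Choose $C_q$ so that $T\geq h$, and let $R=|x-y|\geq1$. The same reduction leaves us with $\E\,\ee^{\ii q(\theta(\gamma_x)-\theta(\gamma_y))}$, where $\gamma_x$ and $\gamma_y$ are the two vertical circles.

If $R\geq2L$, stack $\lfloor T/h\rfloor$ boxes of height $h$ and half-width $\lfloor R/L\rfloor L$ around $\gamma_x$. The circle $\gamma_y$ contains none of their inner edges. The top of the stack may coincide with its bottom, which is harmless because we condition on the edges in both faces. As in \eqref{eq:large}, we obtain the bound $\exp(-RT/(4Lh))$.

If $R<2L$, apply the argument for \eqref{eq:small} to the $T$ edges of $\gamma_x$. This gives the bound $\ee^{-\kappa T}\leq\exp(-\kappa RT/(2L))$.
\end{proof}

\end{document}
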